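\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\Ham}{\mathcal H}
\newcommand{\bs}{\bm\sigma}
\newcommand{\bx}{{\bm x}}
\newcommand{\bz}{{\bm z}}
\newcommand{\bk}{{\bm k}}
\newcommand{\be}{{\bm e}}
\newcommand{\sinc}{\operatorname{sinc}}

\title{The ground states of the two-dimensional dipolar Ising model\\ at every value of the exchange coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all the periodic ground states of the square lattice Ising model with nearest neighbor coupling $J$ and dipolar repulsion, for every real $J$ and with no restriction on the domain walls. They are periodic stripes if and only if $J\ge J_0$, where $J_0\approx0.4403$ is an explicit lattice sum. This proves the stripe conjecture with the optimal threshold. Below $J_0$ the ground states are checkerboards with $h\times1$ tiles. The length $h$ equals $1$ in the N\'eel phase and runs through all the integers as $J$ increases to $J_0$.
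\end{abstract}

\section{Review of earlier work and main results}

This paper concerns the zero temperature phase diagram of the standard lattice model for a thin magnetic film with perpendicular anisotropy. Fermi and Giuliani \cite{FG22} proved that stripes minimize its energy under two restrictions: the exchange coupling is large, and the competing states have straight domain walls. We remove both restrictions and obtain the whole phase diagram.

Let $\bs\in\{\pm1\}^{\Z^2}$ be $L$-periodic in both coordinate directions, and let $\Lambda_L=\Z^2/L\Z^2$. For $J\in\mathbb R$, the energy of one period is
\begin{equation}\label{eq:H}
\Ham_L(\bs)=\sum_{\bx\in\Lambda_L}\Bigg[J\sum_{i=1,2}(1-\sigma_\bx\sigma_{\bx+\be_i})-\frac12\sum_{\bz\in\Z^2\setminus\{\bm0\}}\frac{1-\sigma_\bx\sigma_{\bx+\bz}}{|\bz|^3}\Bigg],
\end{equation}
normalized as in \cite{FG22}. The energy per site $\E(\bs)=L^{-2}\Ham_L(\bs)$ does not depend on the choice of the period. For an integer $h\ge1$, define the striped state and the checkerboard state with $h\times1$ tiles by
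\[
\bs_s(h)_\bx=(-1)^{\lfloor x_1/h\rfloor},\qquad \bs_c(h)_\bx=(-1)^{\lfloor x_1/h\rfloor+x_2},
\]
and call $\E_s(h)$ and $\E_c(h)$ their energies per site. A \emph{copy} of a state is its image under a lattice translation, possibly combined with a rotation by $90^\circ$. Thus $\bs_c(1)$ is the N\'eel state, and $\bs_c(\infty):=(-1)^{x_2}$ is a copy of $\bs_s(1)$. The following statement goes back to the computations of \cite{MI95} and is Conjecture 1 of \cite{FG22}.

\begin{conjecture}\label{conj}
Let $J$ be large enough, let $h^*$ minimize $\E_s$, and let $2h^*$ divide $L$. Then the minimizers of $\Ham_L$ are exactly the $L$-periodic copies of the stripes of optimal width.
\end{conjecture}

Giuliani, Lebowitz and Lieb \cite{GLL06,GLL07} used reflection positivity to prove this among the states that depend on one coordinate only. The main theorem of \cite{FG22} covers the states whose domain walls are unions of horizontal and vertical lines, for $J$ above an unspecified constant. Without constraints on the walls, stripes were shown to be optimal near the ferromagnetic transition for interactions $|\bz|^{-p}$ with $p>4$ \cite{GS16}, and for continuum analogues with $p\ge4-\epsilon$ \cite{DR19,K22}. Recently Reggiani \cite{R26a,R26b} proved the optimality of lamellae for the continuum Ohta--Kawasaki and Yukawa energies. None of these results applies to \eqref{eq:H} with arbitrary walls.

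For moderate $J$, the expected picture comes from comparing trial states. Rastelli, Regina and Tassi \cite{RRT06} found in this way that the N\'eel and striped phases are separated by a narrow window, in which all the states $\bs_c(h)$ appear in turn. Our theorem confirms this picture. We call \emph{corner} a plaquette with an odd number of minus spins, and we denote by $n_L(\bs)$ the number of corners in one period.

\begin{theorem}\label{thm:main}
Let
\[
J_0=\sum_{n\ge1}\ \sum_{m\in\Z}\frac{(-1)^m\,n}{(m^2+n^2)^{3/2}} .
\]
There are numbers $-\infty=I_0<I_1<I_2<\dots<J_0<J_1<J_2<\cdots$, with $I_h\to J_0$ and $J_h\to\infty$, for which the following holds. Given $J\in\mathbb R$, let $\mathcal G(J)$ consist of the copies of
\[
\bs_c(h)\ \text{ for each $h\ge1$ with } I_{h-1}\le J\le I_h,\qquad
\bs_s(h)\ \text{ for each $h\ge1$ with } J_{h-1}\le J\le J_h .
\]
The states in $\mathcal G(J)$ have a common energy per site $e_0(J)$. There is $\kappa(J)>0$ such that, for all $L$ and all $L$-periodic $\bs$,
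\begin{equation}\label{eq:main}
\Ham_L(\bs)\ge L^2e_0(J)+\kappa(J)\,n_L(\bs).
\end{equation}
Moreover, $\Ham_L(\bs)=L^2e_0(J)$ if and only if $\bs\in\mathcal G(J)$.
\end{theorem}

In particular, the conclusion of Conjecture \ref{conj} holds for every $J\ge J_0$, including the couplings at which two widths are optimal. For $J<J_0$ no striped state is a ground state, so the threshold cannot be lowered. The transition points are given by \eqref{eq:Ih} and \eqref{eq:Jh}. Their known numerical values \cite{RRT06,FRA12}, which we do not use, are $I_1\approx0.4152$, $J_0\approx0.4403$, $J_1\approx1.2585$ and $J_2\approx2.1724$. If $\mathcal G(J)$ contains no $L$-periodic state, the theorem gives a strict lower bound but does not identify the minimizers of $\Ham_L$.

\begin{corollary}\label{cor}
Every $\bs^*\in\mathcal G(J)$ is a strict infinite volume ground state. More precisely, flipping the spins of $\bs^*$ in a finite nonempty set raises the energy by at least $\kappa(J)$.
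\end{corollary}

The proof goes as follows. The energy is affine in $J$, so it is enough to treat the half-line $J\le J_0$ and the points $J_h$. For $J\le J_0$ we expand around the N\'eel state and apply a chessboard estimate to each row and column. At $J=J_h$ we write $\E(\bs)-\E_s(h)$ as a sum of three terms, all of which vanish on the stripes of both widths $h$ and $h+1$. The first is nonnegative by the triangle inequality. The second is the average of $(\mathcal N-h)(\mathcal N-h-1)$, where $\mathcal N$ counts the spins that disagree with the center of a cross with arms of length $h$. It is nonnegative because $\mathcal N$ is an integer. The third is a quadratic form with an explicit Fourier symbol, and most of the work goes into bounding this symbol from below for every $h$.

Several ingredients come from earlier work. The splitting of the energy into rows, columns and a positive remainder is in the spirit of \cite{GLL11,GS16,GR19,DR19}. Bounding a completely monotone interaction by Hermite interpolation is a standard device in linear programming bounds \cite{CK07}. Reggiani \cite{R26a} combines a translation inequality with a Fourier minorant built from the factor $1+\cos hk$, for a single real width $h$; formula \eqref{eq:Pgamma} is a lattice analogue for two widths. The inequality for $\mathcal N$ belongs to the classical family of hypermetric inequalities \cite{DL97}. Its role here is to account for the fact that widths are integers, and this is what allows us to reach every $J$.

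\section{Periodic nature of the unconstrained minimizers}

Fix an $L$-periodic $\bs$, and write $\langle\cdot\rangle$ for the average over $\bx\in\Lambda_L$. Let $\nu$ be the probability measure that gives mass $|\langle\sigma_\bx e^{-i\bk\cdot\bx}\rangle|^2$ to each $\bk$ in the dual torus. We only integrate functions that are even in $k_1$ and in $k_2$, so we regard $\nu$ as a measure on $[0,\pi]^2$. Set
\[
\chi_n(k)=1-\cos nk,\qquad s_i=\sin^2(k_i/2),\qquad c_i=\cos^2(k_i/2).
\]
Then $\E(\bs)=\int\omega\,d\nu$, where
\[
\omega(\bk)=J\big[\chi_1(k_1)+\chi_1(k_2)\big]-\Phi(\bk),\qquad
\Phi(\bk)=\frac12\sum_{\bz\ne\bm0}\frac{1-\cos(k_1z_1)\cos(k_2z_2)}{|\bz|^3}.
\]
By Parseval's identity,
\begin{equation}\label{eq:plaq}
\begin{aligned}
\big\langle(\sigma_\bx-\sigma_{\bx+\be_1}-\sigma_{\bx+\be_2}+\sigma_{\bx+\be_1+\be_2})^2\big\rangle&=16\textstyle\int s_1s_2\,d\nu,\\
\big\langle(\sigma_\bx+\sigma_{\bx+\be_1}+\sigma_{\bx+\be_2}+\sigma_{\bx+\be_1+\be_2})^2\big\rangle&=16\textstyle\int c_1c_2\,d\nu .
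\end{aligned}
\end{equation}
Each of the two integrals is therefore at least $n_L(\bs)/(4L^2)$. If the first vanishes, then $\bs$ is a function of $x_1$ plus a function of $x_2$. Since $\bs$ takes only two values, it then depends on one coordinate only. If the second vanishes, the same is true of $(-1)^{x_1+x_2}\sigma_\bx$.

Let $K_1$ be the modified Bessel function and $b(z)=zK_1(z)=\int_z^\infty\sqrt{t^2-z^2}\,e^{-t}dt$. Poisson summation and the integral formulas for $K_1$ in \cite[\S10.32]{NIST} give, for $n\ge1$,
\begin{equation}\label{eq:vk}
v_k(n):=\sum_{m\in\Z}\frac{\cos mk}{(m^2+n^2)^{3/2}}=\frac2{n^2}\sum_{j\in\Z}b\big(n|k+2\pi j|\big)=\int_0^\infty e^{-nt}\rho_k(t)\,dt,
\end{equation}
where $\rho_k(t)=2\sum_j\sqrt{(t^2-(k+2\pi j)^2)_+}\ge0$. Put $\phi(k)=\Phi(k,0)=\sum_{n\ge1}v_0(n)\chi_n(k)$. Then
\begin{equation}\label{eq:split}
\Phi(\bk)=\phi(k_1)+\sum_{n\ge1}v_{k_1}(n)\chi_n(k_2)=\phi(k_1)+\phi(k_2)-W(\bk),
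\end{equation}
where the last equality defines $W$. Note that $W$ vanishes on the axes.

We write $\rho_0(t)=2t+\tilde\rho(t)$, where $\tilde\rho\ge0$ is supported in $[2\pi,\infty)$. Any quantity that is linear in $\rho_0$ splits accordingly, and we mark its two parts by a circle and by a tilde. For example, $v_0^\circ(n)=2/n^2$ and $\phi^\circ(k)=\pi k-k^2/2$. The following bounds are proved in the Appendix.

\begin{lemma}\label{lem:symbol}
For all $n\ge1$,
\begin{equation}\label{eq:small}
0<n^2v_\pi(n)\le0.43\cdot17^{1-n},\qquad 0<n^2\tilde v_0(n)\le0.43\cdot17^{1-2n}.
\end{equation}
Moreover, the following hold on $[0,\pi]^2$, with $S=s_1+s_2$.
\begin{enumerate}
\item[(i)] $W$ is nondecreasing in each variable. If $k_1,k_2\le1.8$, then
\[W(\bk)\ge\pi(k_1+k_2-|\bk|)-0.026\,k_1^2k_2^2.\]
\item[(ii)] $\Phi(\bk)\le\Phi(k_1,\pi)+\Phi(\pi,k_2)-\Phi(\pi,\pi)-\frac14c_1c_2$.
\item[(iii)] If $S\le1$ and $\sin^2(k'/2)=S$, then $\Phi(\bk)\le\phi(k')-s_1s_2$.
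\item[(iv)] If $S\ge1$, then $\Phi(\bk)\le\phi(\pi)+0.92\,(S-1)-\frac14c_1c_2$.
\end{enumerate}
\end{lemma}

\subsection{The checkerboard phases}

We first consider the states $(-1)^{x_2}\tau_{x_1}$, where $\tau$ is an $L$-periodic spin sequence. By \eqref{eq:split}, their energy per site is
\[
\E_\pi(\tau)=\omega(0,\pi)+Jf(1)-\sum_{n\ge1}v_\pi(n)f(n),\qquad f(n)=\frac1L\sum_{x=1}^L(1-\tau_x\tau_{x-n}).
\]
A \emph{block} of $\tau$ is a maximal interval on which $\tau$ is constant. Let $\ell(x)\in\mathbb N\cup\{\infty\}$ be the length of the block that contains $x$, and define
\[
A(\ell)=\int_0^\infty\frac{\tanh(\ell t/2)}{4\sinh^2(t/2)}\,\rho_\pi(t)\,dt .
\]
This function is increasing and strictly concave. It satisfies $A(1)\ge v_\pi(1)$, and it converges exponentially fast to $\sum_nn\,v_\pi(n)=J_0$. The next lemma is the chessboard estimate of \cite{GLL06,GLL07}. We include a direct proof, which also gives the cases of equality.

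\begin{lemma}\label{lem:chess}
One has $\E_c(\ell)=\omega(0,\pi)+\frac2\ell\big(J-A(\ell)\big)$ and $\E_\pi(\tau)\ge\frac1L\sum_{x=1}^L\E_c(\ell(x))$. Equality holds if and only if all blocks have the same length.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:chess}]
The case of constant $\tau$ is trivial. Otherwise, let $\ell_i$ be the successive block lengths. Fix $q=e^{-t}$ and put $m_x=(1-q)\sum_{n\ge0}q^n\tau_{x-n}$, so that $m_x=qm_{x-1}+(1-q)\tau_x$. Let $y_i\in(-1,1)$ be the value of $\tau_xm_x$ at the last site of block $i$. At the $j$-th site of that block, $1-\tau_xm_x=q^j(1+y_{i-1})$. Hence $1-y_i=q^{\ell_i}(1+y_{i-1})$. Summing over one period,
\[
L\sum_{n\ge1}q^nf(n)=\sum_x\frac{1-\tau_xm_x}{1-q}=\frac1{4\sinh^2(t/2)}\sum_i(y_{i-1}+y_i).
\]
Set $T_i=\tanh(\ell_it/2)$ and $d_i=y_i-y_{i-1}$. The recursion for $y_i$ reads $y_{i-1}+y_i=T_i(2-d_i)$, which implies
\[
y_{i-1}+y_i=2T_i-\tfrac12T_id_i^2-\tfrac12(y_i^2-y_{i-1}^2).
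\]
The last term telescopes. Integration against $\rho_\pi$ now gives $L\sum_nv_\pi(n)f(n)\le2\sum_iA(\ell_i)$. Equality holds exactly when all $d_i$ vanish, that is, when all $\ell_i$ agree. Since $Lf(1)$ is twice the number of blocks, both claims follow.
\end{proof}

For $h\ge1$ we obtain
\begin{equation}\label{eq:Ih}
\E_c(h)-\E_c(h+1)=\frac{2(J-I_h)}{h(h+1)},\qquad I_h:=(h+1)A(h)-hA(h+1).
\end{equation}
By strict concavity $I_h$ is strictly increasing, and $I_h\to J_0$. So, for $J<J_0$, the minimizers of $\E_c$ over $\mathbb N\cup\{\infty\}$ are the $h$ with $I_{h-1}\le J\le I_h$. For $J=J_0$ the only minimizer is $h=\infty$.

We now allow arbitrary states. A site can gain energy from both its row and its column only next to a plaquette with nonzero total spin, and such a plaquette costs more than the gain.

\begin{lemma}\label{lem:low}
Theorem \ref{thm:main} holds for $J\le J_0$, with $e_0=\min_\ell\E_c(\ell)$ and $\kappa=1/32$.
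\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:low}]
The difference $\E_c(1)-\E_c(\ell)$ is nondecreasing in $J$. Evaluating it at $J_0$ and using \eqref{eq:small}, we find
\[
0\le\Delta:=\E_c(1)-e_0\le2\big(J_0-A(1)\big)\le\sum_{n\ge2}n^2v_\pi(n)<0.03 .
\]
By Lemma \ref{lem:symbol}(ii), $\omega(\bk)\ge\omega(k_1,\pi)+\omega(\pi,k_2)-\E_c(1)+\frac14c_1c_2$. The integral of $\omega(k_1,\pi)$ is the average of $\E_\pi$ over the rows of $\bs$, and that of $\omega(\pi,k_2)$ is the average over the columns. Let $\ell_1(\bx)$ and $\ell_2(\bx)$ be the lengths of the horizontal and vertical blocks through $\bx$. Lemma \ref{lem:chess} gives
\begin{align*}
\E(\bs)&\ge\big\langle\E_c(\ell_1)+\E_c(\ell_2)-\E_c(1)\big\rangle+\tfrac14\textstyle\int c_1c_2\,d\nu\\
&\ge e_0-\Delta\,\big\langle\bm1\{\ell_1\ge2,\ \ell_2\ge2\}\big\rangle+\tfrac14\textstyle\int c_1c_2\,d\nu .
\end{align*}
A site with $\ell_1,\ell_2\ge2$ is a vertex of a plaquette in which it agrees with both adjacent vertices. A plaquette with total spin $0$, $\pm2$, $\pm4$ has respectively $0$, $1$, $4$ such vertices. By \eqref{eq:plaq}, the density of these sites is thus at most $4\int c_1c_2\,d\nu$. Hence $\E(\bs)\ge e_0+\frac18\int c_1c_2\,d\nu$, which implies \eqref{eq:main}.

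If $\E(\bs)=e_0$, then $\int c_1c_2\,d\nu=0$, so $\sigma_\bx=(-1)^{x_2}\tau_{x_1}$ up to a rotation. By Lemma \ref{lem:chess}, the blocks of $\tau$ have a common length, and this length minimizes $\E_c$.
\end{proof}

\subsection{An energy identity at the transitions between striped phases}

Fix $h\ge1$ and put $N=2h+1$. The Fourier transforms of $\bs_s(h)$ and $\bs_s(h+1)$ are supported on zeros of
\[
Q(k)=(1+\cos hk)\big(1+\cos(h+1)k\big)=\sum_{m=0}^Nq_m\cos mk .
\]
Here $q_m\ge0$, $q_N=\frac12$, and $q_m=0$ for $h+1<m<N$. For $t>0$ and $1\le n\le2h$, define
\begin{equation}\label{eq:Pgamma}
P_t(n)=\frac1{Q(it)}\sum_{m>n}q_m\sinh\big((m-n)t\big),\qquad
\gamma_t(k)=\frac{Q(k)\sinh t}{2Q(it)(\cosh t-\cos k)},
\end{equation}
and set $P(n)=\int_0^\infty P_t(n)\rho_0(t)\,dt$ and $\gamma(k)=\int_0^\infty\gamma_t(k)\rho_0(t)\,dt$. Then $0<P_t(n)\le e^{-nt}$. Also $\gamma\ge0$, and $\gamma$ vanishes exactly where $Q$ does. For $m\ge1$ one has the elementary identities
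\begin{gather}
\sum_{n\ge1}e^{-nt}\cos nk=\frac{\sinh t}{2(\cosh t-\cos k)}-\frac12,\label{eq:poisson}\\
\frac{\sinh t\,(\cosh mt-\cos mk)}{2(\cosh t-\cos k)}=\frac{\sinh mt}2+\sum_{n=1}^{m-1}\sinh\big((m-n)t\big)\cos nk .\notag
\end{gather}
They imply $\sum_{n\ge1}e^{-nt}\chi_n(k)=\gamma_t(0)-\gamma_t(k)+\sum_{n=1}^{2h}P_t(n)\chi_n(k)$. Therefore
\begin{equation}\label{eq:interp}
\phi(k)=\gamma(0)-\gamma(k)+\sum_{n=1}^{2h}P(n)\chi_n(k),
\end{equation}
and the same identity holds for the circled parts.

Each function $n\mapsto\sinh((m-n)_+t)$ is convex and vanishes at $n=N$, and the one with $m=N$ is strictly convex. Hence $P(n)/(N-n)$ is strictly decreasing. Define
\begin{equation}\label{eq:Jh}
\lambda=\frac2{h(h+1)}\sum_{n=h+1}^{2h}P(n),\qquad M(n)=\sum_{m=n+1}^{2h}\big[P(m)-\lambda(N-m)\big],\qquad J_h=\sum_{n=0}^{2h-1}|M(n)| .
\end{equation}
The choice of $\lambda$ makes $M(h)=0$. The monotonicity of $P(n)/(N-n)$ then gives
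\begin{equation}\label{eq:signs}
M(n)>0\quad\text{for }n<h,\qquad M(n)\le0\quad\text{for }n>h .
\end{equation}

Let $f_i(n)=\langle1-\sigma_\bx\sigma_{\bx+n\be_i}\rangle=\int\chi_n(k_i)\,d\nu$. The triangle inequality gives $|f_i(n+1)-f_i(n)|\le f_i(1)$. Thus all the summands of
\[
\mathcal D(\bs)=\sum_{i=1,2}\ \sum_{n=0}^{2h-1}\Big[|M(n)|f_i(1)-M(n)\big(f_i(n+1)-f_i(n)\big)\Big]
\]
are nonnegative. Finally, let $\mathcal N_\bx$ be the number of sites $\bx\pm n\be_i$, with $1\le n\le h$ and $i=1,2$, whose spin is opposite to $\sigma_\bx$. Since $\mathcal N_\bx$ is an integer,
\[
\mathcal B(\bs)=\big\langle(\mathcal N_\bx-h)(\mathcal N_\bx-h-1)\big\rangle\ge0 .
\]

\begin{lemma}\label{lem:id}
Let $J=J_h$. Then $\E_s(h)=\E_s(h+1)$ and, for every periodic $\bs$,
\begin{equation}\label{eq:id}
\E(\bs)-\E_s(h)=\mathcal D(\bs)+2\lambda\,\mathcal B(\bs)+\int G\,d\nu,
\end{equation}
where $\Sigma(k)=\sum_{n=1}^h\chi_n(k)$ and
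\[
G(\bk)=\gamma(k_1)+\gamma(k_2)-\gamma(0)+W(\bk)-4\lambda\,\Sigma(k_1)\Sigma(k_2).
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:id}]
Write $\Sigma_i=\Sigma(k_i)$. The function $N-2\Sigma(k)=\sin(Nk/2)/\sin(k/2)$ is the Dirichlet kernel. Squaring it gives $\sum_{n=1}^{2h}(N-n)\chi_n=2\Sigma(N-\Sigma)$. By \eqref{eq:split}, \eqref{eq:interp} and a summation by parts,
\[
\E(\bs)=\mathcal D(\bs)+\int\Big\{W+\sum_{i=1,2}\big[\gamma(k_i)-\gamma(0)-2\lambda\Sigma_i(N-\Sigma_i)\big]\Big\}d\nu .
\]
Next, $\sigma_\bx\mathcal N_\bx=\frac12\sum_{i,n,\pm}(\sigma_\bx-\sigma_{\bx\pm n\be_i})$ is the image of $\bs$ under the Fourier multiplier $\Sigma_1+\Sigma_2$. Hence $\langle\mathcal N\rangle=\int(\Sigma_1+\Sigma_2)\,d\nu$ and $\langle\mathcal N^2\rangle=\int(\Sigma_1+\Sigma_2)^2d\nu$, so that
\[
\mathcal B(\bs)=h(h+1)+\int\Big[2\Sigma_1\Sigma_2-\sum_{i=1,2}\Sigma_i(N-\Sigma_i)\Big]d\nu .
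\]
This proves \eqref{eq:id} with $\E_s(h)$ replaced by the constant $-\gamma(0)-2\lambda h(h+1)$.

It remains to see that the three terms on the right vanish on $\bs_s(h)$ and $\bs_s(h+1)$. For these states $f_2=0$, while $f_1(n+1)-f_1(n)$ equals $f_1(1)$ for $n<h$ and $-f_1(1)$ for $h<n<2h$. So $\mathcal D=0$ by \eqref{eq:signs}. Moreover $\mathcal N\equiv h+1$ for the first state and $\mathcal N\equiv h$ for the second, so $\mathcal B=0$. Finally, $\nu$ is carried by the points $(k_1,0)$ with $Q(k_1)=0$, and there $G=\gamma(k_1)=0$.
\end{proof}

\subsection{A priori estimates}

Our next goal is to find $\kappa_h>0$ such that, at $J=J_h$,
\begin{equation}\label{eq:goal}
\E(\bs)-\E_s(h)\ge\kappa_h\int s_1s_2\,d\nu .
\end{equation}
This rules out every minimizer that depends on both coordinates.

\subsubsection{Excluding corners at the first transition}

For $h=1$ the symbol $G$ is slightly negative near $(\pi,\pi)$. We correct it by using a part of the term $\mathcal B$.

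\begin{lemma}\label{lem:one}
For $h=1$, inequality \eqref{eq:goal} holds with $\kappa_1=0.02$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:one}]
Here $\lambda=P(2)$. The function $\gamma^\circ$ vanishes at $\pi$ and has a double zero at $\pi/2$. Inserting this in \eqref{eq:interp} gives $P^\circ(1)=\pi/2$ and $P^\circ(2)=\pi/4-\pi^2/16$. Since $0\le\tilde P(n)\le\tilde v_0(n)$, the bound \eqref{eq:small} yields
\[
P(1)\ge\pi/2,\qquad\lambda<0.169 .
\]
As a function of $s=\sin^2(k/2)$, the sum in \eqref{eq:interp} is the polynomial $p(s)=2P(1)s+8\lambda s(1-s)$. Also $\Sigma=2s$. With $S=s_1+s_2$, we therefore have
\[
G=\gamma(0)+p(S)-\Phi(\bk),\qquad\mathcal B(\bs)=\int(2S-1)(2S-2)\,d\nu .
\]
The square of a sum of three spins is at least $1$. Consequently,
\begin{align*}
0&\le\frac18\sum_\pm\big\langle(\sigma_\bx+\sigma_{\bx+(1,\pm2)}+\sigma_{\bx+(2,\pm1)})^2-1\big\rangle\\
&=\frac12\int\big[1+\cos k_1\cos2k_2+\cos2k_1\cos k_2+\cos k_1\cos k_2\big]d\nu
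=\mathcal B(\bs)+2\int s_1s_2(5-4S)\,d\nu .
\end{align*}
Apply this to one quarter of the term $2\lambda\mathcal B$ in \eqref{eq:id}. The result is $\E(\bs)-\E_s(1)\ge\int G_1\,d\nu$, where
\[
G_1=\gamma(0)+p(S)-\Phi(\bk)-\lambda s_1s_2(5-4S).
\]
If $S\le1$, Lemma \ref{lem:symbol}(iii) and \eqref{eq:interp} give $G_1\ge\gamma(k')+(1-5\lambda)s_1s_2\ge0.15\,s_1s_2$.

If $S=1+r$ with $0\le r\le1$, then $s_1s_2=r+c_1c_2$. Since $\phi(\pi)=\gamma(0)+p(1)$, Lemma \ref{lem:symbol}(iv) gives
\begin{align*}
G_1&\ge p(1+r)-p(1)-0.92\,r-\lambda r(1-4r)+(\tfrac14-\lambda)c_1c_2\\
&=r\big[2P(1)-9\lambda-4\lambda r-0.92\big]+(\tfrac14-\lambda)c_1c_2 .
\end{align*}
The bracket is at least $\pi-13\cdot0.169-0.92>0.02$, and $\frac14-\lambda>0.02$. So $G_1\ge0.02\,s_1s_2$ in this case too.
\end{proof}

\subsubsection{Excluding corners at the higher transitions}

For $h\ge2$ the symbol $G$ itself is nonnegative. The natural length scale is $H=h+\frac12$, and we set
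\[
\delta=1/N\le1/5,\qquad F=H\gamma^\circ(0),\qquad C=HN^2\lambda,\qquad\bar\xi(k)=\min\{H^2k^2,20\}.
\]
We shall use the following constants.
\begin{equation}\label{eq:consts}
\begin{array}{c|ccccc}
&\bar F&\bar C&\eta&a_1&a_0\\ \hline
h=2&2.68&2.514&0.0115&0.0354&0.00125\\
h\ge3&2.70&2.667&0.0067&0.0373&0.0006
\end{array}
\end{equation}
Let $g(\xi)=a_1e^{-\xi/15}+a_0$. The next lemma collects three elementary estimates, which are proved in the Appendix.

\begin{lemma}\label{lem:num}
Let $h\ge2$.
\begin{enumerate}
\item[(i)] $F\le\bar F$, $C\le\bar C$ and $H\tilde\gamma(0)\le10^{-6}$.
\item[(ii)] $0\le2\Sigma(k)/N\le\frac16\bar\xi\,(e^{-\bar\xi/20}+\eta)$ for $k\in[0,\pi]$, where $\bar\xi=\bar\xi(k)$.
\item[(iii)] $\frac\pi2\xi^{-3/2}-\bar F\xi^{-2}\ge g(\xi)$ for $6.25\le\xi\le40$.
\end{enumerate}
\end{lemma}

The idea is to compare $G$ with a radial function. This reduces the problem to the subadditivity of a function of one variable.

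\begin{lemma}\label{lem:two}
For $h\ge2$, one has $G\ge10^{-5}H^{-1}s_1s_2$ on $[0,\pi]^2$. In particular, \eqref{eq:goal} holds.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:two}]
In the variable $\xi=H^2k^2$, the zeros $k=\pi/(h+1)$ and $k=\pi/h$ of $Q$ become
\[
\xi_-=\frac{\pi^2}{(1+\delta)^2}\in[6.25,\pi^2],\qquad\xi_+=\frac{\pi^2}{(1-\delta)^2}.
\]
Define
\[
\varphi(\xi)=\pi\sqrt\xi-F+H\gamma^\circ(\sqrt\xi/H)\,\bm1\{\xi\le\xi_-\},\qquad R(\xi)=\varphi(\xi)/\xi .
\]
Since $\gamma^\circ$ has a double zero at $\pi/(h+1)$, the function $R$ is $C^1$ on $(0,\infty)$. We claim that
\begin{equation}\label{eq:Rprime}
-R'(\xi)\ge g(\xi)\qquad\text{for }0<\xi\le40 .
\end{equation}
For $\xi\ge\xi_-$ we have $-R'(\xi)=g_0(\xi):=\frac\pi2\xi^{-3/2}-F\xi^{-2}$, and the claim follows from Lemma \ref{lem:num}.

For $\xi\le\xi_-$, let $\sinc z=\sin z/z$. By \eqref{eq:interp}, $R$ coincides there with
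\[
\hat R(\xi):=\frac{\pi\sqrt\xi-F+H\gamma^\circ(\sqrt\xi/H)}\xi=\frac1N+\frac1N\sum_{n=1}^{2h}n^2P^\circ(n)\sinc^2\Big(\frac{n\sqrt\xi}N\Big).
\]
We have $\sinc^2(n\sqrt\xi/N)=\prod_{j\ge1}\big(1-n^2\xi/(\pi Nj)^2\big)^2$. For $n\le2h$, each linear factor is nonnegative and decreasing on $[0,\xi_+]$. By the Leibniz rule, the derivatives of the product alternate in sign on this interval. Thus $-\hat R'$ is convex on $[0,\xi_+]$.

The double zeros of $\gamma^\circ$ give $-\hat R'(\xi_\pm)=g_0(\xi_\pm)$. So on $[0,\xi_-]$ the function $-R'$ lies above the affine function $l$ with $l(\xi_\pm)=g_0(\xi_\pm)$. Using $F/\pi^2<0.275$, we compute
\[
l(0)=\frac1{\pi^2}\Big[\frac{5+10\delta^2+\delta^4}4-\frac F{\pi^2}(3+10\delta^2+3\delta^4)\Big]>0.04>g(0).
\]
Also $l(\xi_-)\ge g(\xi_-)$. Since $g$ is convex, $l\ge g$ on $[0,\xi_-]$, and \eqref{eq:Rprime} is proved.

Now let $\xi_i=\bar\xi(k_i)$ and $X=\xi_1+\xi_2\le40$. We may assume $\xi_1\xi_2>0$, because $G\ge0$ on the axes. By \eqref{eq:Rprime} and two applications of Jensen's inequality,
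\begin{equation}\label{eq:subadd}
\begin{aligned}
\varphi(\xi_1)+\varphi(\xi_2)-\varphi(X)&=\sum_{i=1,2}\xi_i\big[R(\xi_i)-R(X)\big]\\
&\ge\xi_1\xi_2\big[g(X-\tfrac12\xi_2)+g(X-\tfrac12\xi_1)\big]\ge2\,\xi_1\xi_2\,g(\tfrac34X).
\end{aligned}
\end{equation}

We bound the terms of $G$ one at a time. Since $\gamma^\circ\ge0$ and $\xi_-<20$, we have
\[
H\gamma^\circ(k_i)\ge\varphi(\xi_i)-\pi\sqrt{\xi_i}+F,\qquad\varphi(X)\ge\pi\sqrt X-F .
\]
Since $\sqrt{\xi_i}/H\le\min\{k_i,1.8\}$, Lemma \ref{lem:symbol}(i) gives
\[
HW(\bk)\ge\pi\big(\sqrt{\xi_1}+\sqrt{\xi_2}-\sqrt X\big)-0.026\,H^{-3}\xi_1\xi_2 .
\]
Together with \eqref{eq:subadd}, these bounds imply
\begin{equation}\label{eq:A}
H\big[\gamma^\circ(k_1)+\gamma^\circ(k_2)-\gamma^\circ(0)+W(\bk)\big]\ge\xi_1\xi_2\big[2a_1e^{-X/20}+2a_0-0.026\,H^{-3}\big].
\end{equation}
Next, for $t\ge2\pi$,
\[
\frac{\gamma_t(k)}{\gamma_t(0)}\ge\frac{\cos^2(hk/2)\cos^2((h+1)k/2)}{1+k^2/t^2}\ge1-\frac{h^2+(h+1)^2+1}4\,k^2\ge1-H^2k^2 .
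\]
Hence $\tilde\gamma(k_i)\ge\tilde\gamma(0)(1-d_i)$, where $d_i=\min\{1,\xi_i\}$. As $1-d_1-d_2\ge-d_1d_2$, we get
\begin{equation}\label{eq:B}
H\big[\tilde\gamma(k_1)+\tilde\gamma(k_2)-\tilde\gamma(0)\big]\ge-10^{-6}\xi_1\xi_2 .
\end{equation}
Finally, Lemma \ref{lem:num} and the inequality $e^{-\xi_1/20}+e^{-\xi_2/20}\le1+e^{-X/20}$ give
\begin{equation}\label{eq:C}
4H\lambda\,\Sigma(k_1)\Sigma(k_2)\le C'\xi_1\xi_2\,(e^{-X/20}+\eta),\qquad C'=\bar C(1+\eta)/36 .
\end{equation}
Combining \eqref{eq:A}, \eqref{eq:B} and \eqref{eq:C},
\[
HG\ge\xi_1\xi_2\Big[(2a_1-C')e^{-X/20}+2a_0-C'\eta-0.026\,H^{-3}-10^{-6}\Big].
\]
For $h=2$ we have $C'<0.0707<2a_1$ and $C'\eta+0.026H^{-3}<0.00248$, while $2a_0=0.0025$. For $h\ge3$ we have $C'<0.0746=2a_1$ and $C'\eta+0.026H^{-3}<0.00111$, while $2a_0=0.0012$. In both cases the bracket exceeds $10^{-5}$. Since $\xi_i\ge s_i$, the lemma follows.
\end{proof}

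\subsubsection{Excluding mixtures of stripes}

At $J=J_h$ the widths $h$ and $h+1$ have the same energy. We still have to show that a minimizer cannot contain both.

\begin{lemma}\label{lem:rigid}
If $J=J_h$ and $\E(\bs)=\E_s(h)$, then $\bs$ is a copy of $\bs_s(h)$ or of $\bs_s(h+1)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:rigid}]
By \eqref{eq:goal} and \eqref{eq:plaq}, we may assume that $\sigma_\bx=\tau_{x_1}$. Then $G=\gamma(k_1)\ge0$ on the support of $\nu$, so all three terms on the right of \eqref{eq:id} vanish.

From $\mathcal D=0$ and \eqref{eq:signs} we get $f_1(h)=hf_1(1)$. This means that $h$ consecutive bonds never contain two walls, so every block has length at least $h$. From $\mathcal B=0$ we get $\mathcal N\ge h$ at every site. This excludes constant $\tau$. It also excludes a block of length $h+2$ or more, whose second site would have $\mathcal N=h-1$. So every block has length $h$ or $h+1$.

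From $\int\gamma(k_1)\,d\nu=0$ we see that the Fourier transform of $\tau$ is supported on the zeros of $(1+e^{ihk})(1+e^{i(h+1)k})$. Equivalently,
\[
\tau_x+\tau_{x+h}+\tau_{x+h+1}+\tau_{x+2h+1}=0\qquad\text{for all }x .
\]
Suppose that there is a wall between $x+h$ and $x+h+1$. Then $\tau_x=\tau_{x+h}$ if and only if $\tau_{x+2h+1}=\tau_{x+h+1}$. In other words, the block to the left of the wall has length $h+1$ if and only if the block to its right does. Thus all blocks have the same length.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Lemma \ref{lem:low} covers $J\le J_0$. It shows in particular that, at $J_0$, the minimizers of $\E$ are the copies of $\bs_s(1)$. By Lemmas \ref{lem:id}, \ref{lem:one}, \ref{lem:two} and \ref{lem:rigid}, the minimizers at $J_h$, $h\ge1$, are the copies of $\bs_s(h)$ and $\bs_s(h+1)$, and \eqref{eq:main} holds there.

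The difference $\E_s(h)-\E_s(h+1)$ is increasing in $J$. It is negative at $J_{h-1}$ and zero at $J_h$, so $J_{h-1}<J_h$ for all $h\ge1$. Suppose that $J_h$ had a finite limit $\bar J$. At $J=\bar J$ the sequence $\E_s(h)$ would be decreasing. It tends to $0$ by dominated convergence, so it would be positive. But $\E_s(h)\le\frac2h\big(\bar J-\sum_{n\le h}2/n\big)$, which is negative for large $h$. Hence $J_h\to\infty$.

Finally, let $J_{h-1}<J<J_h$. The quantity $\E(\bs)-\E_s(h)$ is affine in $J$, so it is a convex combination, with positive weights, of its values at $J_{h-1}$ and $J_h$. This gives \eqref{eq:main}. It also shows that $\E(\bs)=\E_s(h)$ only if $\bs$ is a minimizer at both endpoints, that is, only if $\bs$ is a copy of $\bs_s(h)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $U$ be the flipped set, and let $L$ be a large multiple of the period of $\bs^*$. Let $\bs^L$ be obtained from $\bs^*$ by flipping the spins in $U+L\Z^2$. The state $\bs^*$ has no corners, and some plaquette contains exactly one site of $U+L\Z^2$. So $n_L(\bs^L)\ge1$, and \eqref{eq:main} gives $\Ham_L(\bs^L)-\Ham_L(\bs^*)\ge\kappa(J)$. The interaction is summable, so as $L\to\infty$ the left side converges to the energy cost of flipping $U$.
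\end{proof}

\appendix
\section{Appendix. Proofs of Lemmas \ref{lem:symbol} and \ref{lem:num}}

\begin{proof}[Proof of Lemma \ref{lem:symbol}]
We have $b(z)=e^{-z}\int_0^\infty\sqrt{y+2z}\,\sqrt y\,e^{-y}dy$. Jensen's inequality gives
\[
b(z)\le\bar b(z):=\sqrt{\tfrac\pi2\big(z+\tfrac34\big)}\;e^{-z}.
\]
Here $\bar b(\pi)<0.107$, and $\bar b(z+\pi)<\bar b(z)/17$ for $z\ge\pi$. Thus $\bar b(m\pi)\le0.107\cdot17^{1-m}$ for $m\ge1$. Summing geometric series in \eqref{eq:vk} proves \eqref{eq:small}. In particular, $2\sum_nn^2v_\pi(n)<0.92$.

\smallskip
\emph{A product formula.} Let $q=e^{-u}$ and $\vartheta(k)=\sum_{n\in\Z}q^{n^2}\cos nk$. From $|\bz|^{-3}=\frac2{\sqrt\pi}\int_0^\infty e^{-u|\bz|^2}\sqrt u\,du$ we get
\[
\Phi(\bk)=\int_0^\infty\big[\vartheta(0)^2-\vartheta(k_1)\vartheta(k_2)\big]\,dm(u),\qquad dm(u)=\sqrt{u/\pi}\;du .
\]
Jacobi's triple product formula \cite[\S20.5]{NIST} reads
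\[
\vartheta(k)=\vartheta(\pi)\prod_{n\ge1}\big(1+r_n\cos^2(k/2)\big),\qquad r_n=\frac{4q^{2n-1}}{(1-q^{2n-1})^2},
\]
with $\vartheta(\pi)>0$. So $\vartheta$ is decreasing on $[0,\pi]$. It follows that $W=\int\prod_{i}\big(\vartheta(0)-\vartheta(k_i)\big)\,dm$ is nondecreasing in each variable.

For $q\le1/3$ we have $\vartheta(\pi)\,r_1\ge4q(1-2q)/(1-q)^2\ge3q$. Hence
\begin{equation}\label{eq:quarter}
\int\vartheta(\pi)^2r_1^2\,dm\ge\frac9{\sqrt\pi}\int_{\log3}^\infty e^{-2u}du=\frac1{2\sqrt\pi}>\frac14 .
\end{equation}

\smallskip
\emph{Proof of (ii).} The expression $\Phi(k_1,\pi)+\Phi(\pi,k_2)-\Phi(\pi,\pi)-\Phi(\bk)$ equals $\int\prod_i\big(\vartheta(k_i)-\vartheta(\pi)\big)\,dm$. Now use $\vartheta(k_i)-\vartheta(\pi)\ge\vartheta(\pi)r_1c_i$ and \eqref{eq:quarter}.

\smallskip
\emph{Proof of (iii) and (iv).} We can write $\vartheta(k_1)\vartheta(k_2)=Y(2-S,\,c_1c_2)$, where
\[
Y(\alpha,\beta)=\vartheta(\pi)^2\prod_{n\ge1}(1+r_n\alpha+r_n^2\beta).
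\]
This is a power series with nonnegative coefficients, so $\partial_\beta Y$ is nondecreasing in $\alpha,\beta\ge0$.

Let $S\ge1$ and $\sin^2(k'/2)=S-1$. The point $(\pi,k')$ has the same $\alpha$ as $\bk$, and it has $\beta=0$. By \eqref{eq:quarter}, $\Phi(\bk)\le\Phi(\pi,k')-\frac14c_1c_2$. Since $\chi_n\le n^2\chi_1$, formula \eqref{eq:split} gives $\Phi(\pi,k')\le\phi(\pi)+0.92\,(S-1)$. This proves (iv).

Let $S\le1$ and $\sin^2(k'/2)=S$. The point $(k',0)$ has the same $\alpha\ge1$ as $\bk$, and it has $\beta=1-S=c_1c_2-s_1s_2$. Therefore $\Phi(\bk)\le\phi(k')-\mu s_1s_2$, where $\mu=\int\partial_\beta Y(1,0)\,dm$. To estimate $\mu$, consider the points $(\pi-k,k)$, which have $\alpha=1$ and $\beta=\frac14\sin^2k$. By \eqref{eq:poisson}, $\tilde\phi$ is increasing on $[0,\pi]$, so $\phi(\pi)-\phi(\pi-k)\ge k^2/2$. Using \eqref{eq:split} and dominated convergence,
\[
\mu=\lim_{k\to0}\frac{\Phi(\pi,0)-\Phi(\pi-k,k)}{\frac14\sin^2k}\ge2-2\sum_{n\ge1}n^2v_\pi(n)>1 .
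\]
This proves (iii).

\smallskip
\emph{Proof of the lower bound in (i).} By \eqref{eq:vk} and \eqref{eq:split}, $W=W_0-W_1$, where
\begin{align*}
W_0&=\sum_{n\ge1}\chi_n(k_2)\int_0^\infty2\Big(t-\sqrt{(t^2-k_1^2)_+}\Big)e^{-nt}dt,\\
W_1&=\sum_{n,j\ge1}\frac{2\chi_n(k_2)}{n^2}\big[b(2\pi nj+nk_1)+b(2\pi nj-nk_1)-2b(2\pi nj)\big].
\end{align*}
Let $\psi(y)=\sqrt{k_1^2+y^2}-|y|$. We use the identities
\begin{gather*}
\sum_{n\ge1}e^{-nt}\chi_n(k)=\sum_{j\in\Z}\Big[\frac t{t^2+(2\pi j)^2}-\frac t{t^2+(2\pi j+k)^2}\Big],\\
\int_0^\infty2\Big(t-\sqrt{(t^2-k_1^2)_+}\Big)\frac{t\,dt}{t^2+y^2}=\pi\psi(y).
\end{gather*}
They give
\[
W_0=\pi(k_1+k_2-|\bk|)-\pi\sum_{j\ge1}\big[\psi(2\pi j+k_2)+\psi(2\pi j-k_2)-2\psi(2\pi j)\big].
\]
For $y>0$ we have $\psi''(y)\le k_1^2/y^3$, which is the second derivative of $k_1^2/(2y)$. So the subtracted term is at most
\[
\sum_{j\ge1}\frac{\pi\,k_1^2k_2^2}{2\pi j\,(4\pi^2j^2-k_2^2)}\le\frac{\zeta(3)\,k_1^2k_2^2}{8\pi^2\big(1-(0.9/\pi)^2\big)}<0.017\,k_1^2k_2^2 .
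\]

For $W_1$, note that $b''=b-K_0\le\bar b$. By concavity of the square root, $\bar b(z+y)+\bar b(z-y)\le2\bar b(z)\cosh y$ for $0\le y\le z$. By Taylor's formula, the bracket in $W_1$ is therefore at most $2\bar b(2\pi nj)(\cosh nk_1-1)$. Since $2\chi_n(k_2)/n^2\le k_2^2$ and $k_1\le1.8$,
\[
W_1\le k_1^2k_2^2\sum_{n\ge1}0.1075\cdot17^{1-2n}\;\frac{2(\cosh(1.8\,n)-1)}{1.8^2}<0.009\,k_1^2k_2^2 .
\]
Here the term $n=1$ is less than $0.0083$, and the others add up to less than $0.0003$. This proves (i).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:num}]
\emph{(i)} We have $Q(it)=(\cosh Ht+\cosh\frac t2)^2\ge e^{Nt}/4$. So $\gamma_t(0)=2\coth(t/2)/Q(it)\le9e^{-Nt}$ for $t\ge2\pi$. By \eqref{eq:small},
\[
H\tilde\gamma(0)\le9H\tilde v_0(N)<10^{-6},\qquad\tilde C\le\frac{8H}{1-\delta^2}\sum_{n>h}\tilde v_0(n)<10^{-6}.
\]
The substitution $u=Ht$ and the inequality $z\coth z\le1+z^2/3$ give
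\[
F=8\int_0^\infty\frac{\delta u\coth\delta u}{(\cosh u+\cosh\delta u)^2}\,du\le8\int_0^\infty\frac{1+\delta^2u^2/3}{(1+\cosh u)^2}\,du=\frac83\Big(1+\frac{\pi^2-6}9\,\delta^2\Big).
\]
For $h\ge3$ this is less than $2.70$.

For $n>h$ we have $P_t(n)=\sinh((N-n)t)/(2Q(it))$. Summing over $n$,
\[
C^\circ=\frac8{1-\delta^2}\int_0^\infty\frac{\delta u}{\sinh\delta u}\;\frac{\cosh u-\cosh\delta u}{(\cosh u+\cosh\delta u)^2}\,du .
\]
A comparison of Taylor coefficients shows that $\cosh u-\cosh\delta u\le(1-\delta^2)(1+\delta^2u^2/6)(\cosh u-1)$. Hence
\[
C^\circ\le8\int_0^\infty\frac{\cosh u-1}{(\cosh u+1)^2}\,du=\frac83 .
\]
This settles the case $h\ge3$.

For $h=2$, the function $\gamma^\circ$ vanishes at $\pi$ and has double zeros at $\pi/3$ and $\pi/2$. By \eqref{eq:interp}, these are five linear equations for $\gamma^\circ(0),P^\circ(1),\dots,P^\circ(4)$. Solving them,
\begin{gather*}
P^\circ(3)=\frac{4\pi}{9\sqrt3}-\frac{47\pi^2}{648}=0.090282\ldots,\qquad
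\gamma^\circ(0)=\frac{\pi^2}2-\pi-8P^\circ(3)=1.07095\ldots,\\
P^\circ(4)=\frac14\Big(7P^\circ(3)+\pi-\frac{\pi^2}8-\frac{4\pi}{3\sqrt3}\Big)=0.030367\ldots
\end{gather*}
Thus $F=2.677\ldots$ and $C^\circ=\frac{125}6\big(P^\circ(3)+P^\circ(4)\big)=2.5135\ldots$, as required.

\smallskip
\emph{(ii)} Let $\theta=Hk$ and $\xi=\theta^2$. Then $2\Sigma(k)/N=1-D$, where
\[
D=\frac{\sin\theta}{N\sin\delta\theta}=\frac{\sinc\theta}{\sinc\delta\theta}.
\]
We have $\sinc\theta\ge-0.218$ for all $\theta$, and $1\le1/\sinc z\le1+0.19z^2$ for $0\le z\le0.3\pi$. Hence
\begin{equation}\label{eq:dirichlet}
1-D\le1-\sinc\theta+\delta^2\xi/24\qquad\text{for }\theta\le3\pi/2 .
\end{equation}
Suppose that $y=\xi/20\le1$. The alternating Taylor series give
\[
\frac6\xi(1-\sinc\theta)\le1-y+\frac{10}{21}y^2-\frac{25}{189}y^3+\frac{50}{2079}y^4,\qquad e^{-y}\ge\sum_{j=0}^5\frac{(-y)^j}{j!}.
\]
The second polynomial minus the first equals
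\[
y^2\Big[\frac1{42}-\frac{13}{378}\,y+\Big(\frac1{24}-\frac{50}{2079}\Big)y^2-\frac1{120}\,y^3\Big].
\]
The bracket is decreasing on $[0,1]$, and at $y=1$ it exceeds $-0.0015$. Since $\eta\ge0.0015+\delta^2/4$, the claim follows for $\xi\le20$.

For $\theta\le3\pi/2$, \eqref{eq:dirichlet} also gives $1-D\le1.218+0.93\,\delta^2$. The same bound holds for $3\pi/2\le\theta\le H\pi$, because there $-D\le1/(N\sin\delta\theta)$ is at most the value of $-D$ at $3\pi/2$. As $1.218+0.93\,\delta^2\le\frac{20}6(e^{-1}+\eta)$, the claim follows for $\xi\ge20$.

\smallskip
\emph{(iii)} It suffices to prove that
\[
Z(\theta)=\frac\pi2\theta-\bar F-a_1\theta^4e^{-\theta^2/15}-a_0\theta^4
\]
is positive on $[2.5,6.5]$. With $z=\theta^2/15$,
\[
\big(\theta^4e^{-\theta^2/15}\big)''=15ze^{-z}(12-18z+4z^2)\ge-\frac{15}e\cdot\frac{33}4 .
\]
So $Z''\le2$. On an interval of length $\frac12$, it follows that $Z$ is at least the smaller of its endpoint values minus $\frac1{16}$. The values of $Z$, rounded down, are
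\[
\begin{array}{c|ccccccccc}
\theta&2.5&3&3.5&4&4.5&5&5.5&6&6.5\\ \hline
h=2&0.28&0.35&0.28&0.16&0.11&0.21&0.50&0.96&1.51\\
h\ge3&0.24&0.30&0.23&0.14&0.15&0.37&0.84&1.56&2.45
\end{array}
\]
All of them exceed $\frac1{16}$.
\end{proof}

\end{document}
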